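\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\newcommand{\ord}{{\rm ord}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\simq}{\sim_{\mathbb Q}}
\begin{document}
\bigbreak\centerline{\bf A Uniform Non-Vanishing Theorem and Degree Bounds}
\centerline{\bf for the Generators of the Canonical Ring}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigbreak\noindent{\sc Abstract.} We prove that the canonical ring of
an $n$-dimensional manifold of general type with volume $v$ is
generated in degree at most $C(n)\,v^{n-1}$. The same bound holds for
log smooth Kawamata log terminal pairs of general type whose boundary
coefficients have a fixed denominator, and for such pairs the exponent
$n-1$ is optimal in every dimension. Without a boundary we show that
the exponent cannot be less than $\frac n2-O(\log n)$. We also show
that the degree needed to generate the canonical ring equals, up to a
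factor depending only on $n$, the largest local index of the canonical
model.

\bigbreak\centerline{\bf Table of Contents}

\medbreak\noindent\S1. Results Used on Models, Volumes, and Indices

\smallbreak\noindent\S2. Bounds for Thresholds and Local Indices in
Terms of the Volume

\smallbreak\noindent\S3. Generation from Sections Without Common Zeros

\smallbreak\noindent\S4. Reduction of the Removal of Base Points to
Non-Vanishing

\smallbreak\noindent\S5. A Uniform Non-Vanishing Theorem

\smallbreak\noindent\S6. Completion of the Proof of the Degree Bound

\smallbreak\noindent\S7. Lower Bounds for the Exponent

\smallbreak\noindent\S8. Remarks on the Hypotheses and on What Remains
Open

\bigbreak The main theorem of [Siu 2006] is the finite generation of
the canonical ring of a compact complex algebraic manifold of general
type. Finite generation for all projective Kawamata log terminal (klt)
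pairs is proved in [Birkar-Cascini-Hacon-McKernan 2010], and the log
abundance theorem of the recent preprint [OpenAI 2026] extends it to log
canonical pairs. These results do not say in which degrees the
generators lie. In [Siu 2006, (3.7)] they lie in degree at most
$(n+2)\,m_0!$, but there is no estimate for $m_0$. The purpose of this
paper is to bound the degrees in terms of the dimension and the volume.

\medbreak For a finitely generated graded ring $R$ we let $d(R)$ be the
least $d$ such that $R$ is generated by elements of degree $\le d$.

\bigbreak\noindent{\it Main Theorem.} (a) For positive integers $n$ and
$p$ there is a constant $C(n,p)$ with the following property. Let
$0<\varepsilon\le1$ and let $(X,B)$ be a projective $\varepsilon$-lc pair
of dimension $n$ such that $pB$ is integral and $K_X+B$ is big with
volume $v$. Then the ring
$$
R=\bigoplus_{m=0}^\infty\Gamma\left(X,mp\left(K_X+B\right)\right)
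$$
has a presentation whose generators and relations all have degree
$$
m\le C(n,p)\,\varepsilon^{-n}\,v^{n-1}.
$$
In particular, the canonical ring of a compact complex algebraic
manifold of general type is generated in degree $\le C(n,1)\,v^{n-1}$.

\medbreak\noindent(b) The exponent $n-1$ is optimal. For every $n\ge2$
there are $c(n)>0$ and $n$-dimensional projective log smooth pairs
$(X,B)$, with all coefficients of $B$ equal to $\frac12$ and with
arbitrarily large volume $v$, such that $d(R)\ge c(n)\,v^{n-1}$. (Here
$p=2$ and $\varepsilon=\frac12$.)

\medbreak\noindent(c) For every $n\ge5$ there are $c(n)>0$ and
$n$-dimensional projective manifolds of general type, with arbitrarily
large volume $v$, whose canonical rings satisfy
$$
d(R)\ge c(n)\,v^{\frac12\left(n-2-\left\lceil\log_2(n-1)\right\rceil\right)}.
$$

\bigbreak Thus for pairs the growth in $v$ is determined exactly. For
$B=0$ the best exponent is determined only up to a factor
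$2+o(1)$ as $n\to\infty$, and we do not find its exact value. In terms
of the singularities of the canonical model, however, the answer is
sharp for every single manifold. If $r$ is the largest local index of
the canonical model, then Theorem (6.1) gives
$$
r\le d(R)\le C(n)\,r.
$$

\medbreak The closest earlier results known to us are the following.
For surfaces of general type $d(R)$ is bounded by an absolute constant
[Ciliberto 1983]. For threefolds, and for pairs of dimension two,
[Cascini-Zhang 2014] gives effective finite generation in terms of the
Picard number or the number of boundary components, using the
classification of singularities. In any dimension the boundedness of
canonical models of a fixed volume (see [Hacon-McKernan-Xu 2018])
implies that some bound in terms of $n$ and $v$ exists, but gives no
rate of growth. The effective base point freeness of [Koll\'ar 1993]
gives a bound which is linear in the {\it global\/} Cartier index. That
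index is the least common multiple of the local ones, so a polynomial
bound for the local indices gives in this way only an exponential bound
for $d(R)$. The passage from thresholds to local indices by way of
normalized volumes is used in [Han-Qi-Zhuang 2025] for the models
which occur in the minimal model program of one fixed pair, and we
follow it here. For the Fano counterpart of our threshold estimate,
with the optimal power of $\varepsilon$, see [Bie-Du-Yu 2026].

\bigbreak The paper is organized as follows. The results which we quote
are stated in \S1. The qualitative existence of log canonical models is
one of them, while log abundance is not used. In \S2 we show that the
log canonical threshold of every effective ${\mathbb Q}$-divisor in the
class of $K_X+B$ on the log canonical model is at least a constant times
$\varepsilon/v$. This bounds the local indices by a constant times
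$\varepsilon^{-n}v^{n-1}$.

\medbreak The rest of the proof passes from local indices to generators
with only a constant loss. In \S3 generation is reduced to finding
sections of low degree without common zeros. In \S4 this is reduced, by
the method of Kawamata, Shokurov, and Koll\'ar, to a non-vanishing
statement. The classical argument for non-vanishing counts the zeros of
a Hilbert polynomial. Here the Hilbert function is a quasi-polynomial
with an enormous period, and in \S5 we replace the counting of zeros by
a Fourier argument. Part (a) is proved in \S6, and Parts (b) and (c) in
\S7. Some remarks are collected in \S8.

\bigbreak\noindent{\it Notations.} We work over ${\mathbb C}$ and use the
terminology of [Koll\'ar-Mori 1998]. A pair $(X,B)$ consists of a normal
variety $X$ and an effective ${\mathbb Q}$-divisor $B$ with $K_X+B$
${\mathbb Q}$-Cartier. The log discrepancy of a prime divisor $E$ over
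$X$ is written $A_{X,B}(E)$ or simply $A(E)$. The pair is
$\varepsilon$-lc if $A(E)\ge\varepsilon$ for all $E$, exceptional or not.
A manifold is $1$-lc, and a log smooth klt pair with $pB$ integral is
$\frac1p$-lc. For a ${\mathbb Q}$-Cartier divisor $D$, the number
$\ord_ED$ is the coefficient of $E$ in the pullback of $D$. The
{\it local index} of a ${\mathbb Q}$-Cartier Weil divisor $L$ at $x$ is
the least $m\ge1$ for which $mL$ is Cartier at $x$. A nonzero section
$s$ of $mL$ has an effective ${\mathbb Q}$-Cartier divisor. We write
$\ord_Es$ for the order of this divisor along $E$, and we say that $s$
{\it vanishes} at the points of its support.

\bigbreak

\bigbreak\noindent{\bf \S1. Results Used on Models, Volumes, and Indices}

\bigbreak\noindent(1.1) {\it Theorem} ([Birkar-Cascini-Hacon-McKernan
2010, Corollary 1.1.1]). Let $(X,B)$ be a projective klt pair with
$K_X+B$ big. Then it has a log canonical model. This is a birational
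contraction from $X$ to a normal projective variety $Z$ such that
$K_Z+B_Z$ is ample, where $B_Z$ is the pushforward of $B$, and such that
on a common resolution $f:W\to X$, $g:W\to Z$ the divisor
$f^*(K_X+B)-g^*(K_Z+B_Z)$ is effective and $g$-exceptional.

\medbreak Passing to $(Z,B_Z)$ changes neither the ring $R$ of the Main
Theorem nor the volume, and it does not decrease any log discrepancy.

\bigbreak\noindent(1.2) {\it Theorem} ([Hacon-McKernan-Xu 2014, Theorem
1.3]). Fix $n$ and a set $I\subset[0,1]$ satisfying the descending
chain condition. There are $v_0>0$ and a positive integer $m_0$ such
that, for every projective log canonical pair $(Z,\Delta)$ of dimension
$n$ with coefficients in $I$ and with $K_Z+\Delta$ big, we have
$\vol(K_Z+\Delta)\ge v_0$ and $\left|\lfloor m_0(K_Z+\Delta)\rfloor\right|$
defines a birational map.

\bigbreak\noindent(1.3) {\it Choice of Constants.} Let $(Z,\Delta)$ be a
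projective log canonical pair of dimension $n$ with $p\Delta$ integral
and $K_Z+\Delta$ ample, and let $T$ be a component of $\Delta$ with
coefficient $1$. By adjunction, the restriction of $K_Z+\Delta$ to the
normalization of $T$ is the log canonical divisor of a log canonical
pair whose coefficients lie in a set which depends only on $p$ and
satisfies the descending chain condition [Hacon-McKernan-Xu 2014, Lemma
4.1]. We apply (1.2) in dimensions $n$ and $n-1$ and fix
$0<v_0\le1$ and $m_0$, depending only on $n$ and $p$, such that for
all such $(Z,\Delta)$ and $T$
$$
(K_Z+\Delta)^n\ge v_0,\qquad (K_Z+\Delta)^{n-1}\cdot T\ge v_0,
$$
and $|m_0p(K_Z+\Delta)|$ defines a birational map.

\bigbreak Let $x$ be a closed point of an $n$-dimensional klt pair
$(X,B)$. For a real valuation $w$ centered at $x$, let $\vol(w)$ be the
limit of $n!\,m^{-n}$ times the colength of the ideal $\{w\ge m\}$ of
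${\mathcal O}_{X,x}$. The {\it normalized volume} $\hvol(x,X,B)$ of
[Li 2018] is the infimum of $A(w)^n\,\vol(w)$ over all such $w$ with
finite log discrepancy $A(w)$.

\bigbreak\noindent(1.4) {\it Theorem} ([Xu-Zhuang 2021, Corollary 1.4];
in this form [Han-Qi-Zhuang 2025, Theorem 2.4]). The local index at $x$
of any ${\mathbb Q}$-Cartier Weil divisor on $X$ is at most
$n^n/\hvol(x,X,B)$.

\bigbreak\noindent(1.5) {\it Standard Facts.} We use the negativity
lemma, and the vanishing theorem of Kawamata-Viehweg in its absolute and
relative forms. The latter includes the vanishing of $H^i(X,D)$ for
$i>0$ when $(X,B)$ is projective and klt and $D$ is a
${\mathbb Q}$-Cartier Weil divisor with $D-(K_X+B)$ ample. We also use
that on an $n$-dimensional klt pair a nonzero ideal vanishing at $x$ has
log canonical threshold $\le n$ at $x$. This is [Koll\'ar et al.\ 1992,
Theorem 18.22] applied to general members of the ideal.

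\bigbreak

\bigbreak\noindent{\bf \S2. Bounds for Thresholds and Local Indices in
Terms of the Volume}

\bigbreak In this section $(X,B)$ is as in Part (a) of the Main Theorem,
$K_X+B$ is ample, and $L=p(K_X+B)$.

\bigbreak\noindent(2.1) {\it Theorem.} There is a constant
$C_1=C_1(n,p)$ such that the following statements hold.
\begin{itemize}
\item[(i)] For every effective $D\simq K_X+B$ the log canonical
threshold of $D$ with respect to $(X,B)$ is at least
$\varepsilon/(C_1v)$.
\item[(ii)] $\hvol(x,X,B)\ge C_1^{-n}\varepsilon^nv^{1-n}$ for every
closed point $x$.
\item[(iii)] Every local index of $L$ is at most
$(nC_1)^n\varepsilon^{-n}v^{n-1}$.
\end{itemize}

\bigbreak\noindent(2.2) {\it Idea of the Proof.} Given a divisor
$G\in|kL|$, we make its whole support log canonical boundary and go to
the new log canonical model. The volume goes up only by a factor
depending on $k$, $n$, and $p$. On the new model every component has
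degree at least $v_0$, so that all multiplicities are $O(v)$. (This way
of using adjunction is familiar from the boundedness theory of stable
pairs.) The negativity lemma then spreads the bound to all divisors over
$X$. A second lemma shows that only bounded $k$ need be considered.

\bigbreak\noindent(2.3) {\it Lemma.} Let $k\ge1$ and $G\in|kL|$. For
every prime divisor $E$ over $X$,
$$
\ord_EG\le\frac{kp\,(1+kp)^n\,v}{v_0\,\varepsilon}\,A(E).
$$

\medbreak\noindent{\it Proof.} Let $\pi:Y\to X$ be a log resolution of
$(X,B+G)$. Let $\Sigma$ be the sum of the exceptional prime divisors and
the strict transforms of the components of $G$. Put
$$
\Theta=\sum_{T\subset\Sigma}A(T)\,T,\qquad
K_Y+\Delta=\pi^*(K_X+B)+\Theta,\qquad
P=\frac1{kp}\,\pi^*G+\Theta .
$$
The divisor $\Delta$ has coefficient $1$ along $\Sigma$ and agrees
elsewhere with the strict transform of $B$. So $(Y,\Delta)$ is log smooth
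and log canonical, and $p\Delta$ is integral. The divisor
$P\simq K_Y+\Delta$ is big and effective, and its support is exactly
$\Sigma=\lfloor\Delta\rfloor$. Since $\pi_*\Theta\le G$,
$$
\vol(P)\le\vol(K_X+B+G)=(1+kp)^nv.
$$

For small rational $\eta>0$ the pair $(Y,\Delta-\eta P)$ is klt and
$K_Y+\Delta-\eta P\simq(1-\eta)P$. Let $Z$ be its log canonical model,
and let $f:W\to Y$, $g:W\to Z$ be a common resolution on which $E$
appears. We denote pushforward to $Z$ by a subscript. Then
$P_Z\simq K_Z+\Delta_Z$ is ample. The two divisors
$$
f^*(K_Y+\Delta)-g^*(K_Z+\Delta_Z)\quad{\rm and}\quad f^*P-g^*P_Z
$$
are $g$-exceptional and ${\mathbb Q}$-linearly equivalent to a positive
multiple of the effective exceptional divisor of (1.1). By the
negativity lemma both are equal to that multiple. Hence $(Z,\Delta_Z)$
is log canonical, $g^*P_Z\le f^*P$, and $P_Z^n=\vol(P)$.

\medbreak Every component $T$ of $P_Z$ has coefficient $1$ in $\Delta_Z$,
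so that $P_Z^{n-1}\cdot T\ge v_0$ by (1.3). From
$P_Z^{n-1}\cdot P_Z\le(1+kp)^nv$ we conclude that the coefficient of $T$
in $P_Z$ is at most $(1+kp)^nv/v_0$. Its coefficient in $\Theta_Z$ is at
least $\varepsilon$. Therefore
$$
P_Z\le\lambda\,\Theta_Z,\qquad{\rm where}\quad
\lambda=\frac{(1+kp)^nv}{v_0\,\varepsilon}\ge1 .
$$
Let $\bar G=\frac1{kp}f^*\pi^*G$, which is nef, and let
$Q=(\lambda-1)g^*P_Z-\lambda\bar G$. Then $-Q$ is $g$-nef and
$g_*Q=\lambda\Theta_Z-P_Z\ge0$. By the negativity lemma $Q\ge0$. Thus
$$
\lambda\bar G\le(\lambda-1)g^*P_Z\le(\lambda-1)\left(\bar G+f^*\Theta\right),
$$
which gives $\bar G\le\lambda f^*\Theta$. Finally
$\ord_E\Theta=A_{X,B}(E)-A_{Y,\Delta}(E)\le A_{X,B}(E)$. Q.E.D.

\bigbreak\noindent(2.4) {\it Lemma.} Let $D\simq K_X+B$ be effective and
let $E$ be a prime divisor over $X$. Then there are $1\le k\le3+nm_0$ and
$G\in|kL|$ with $\ord_EG>\ord_ED-A(E)$.

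\medbreak\noindent{\it Proof.} Take a log resolution $\pi:Y\to X$ of the
supports of $B$, $D$, and $L$, on which $E$ appears and on which the map
defined by $|m_0L|$ is a morphism. By (1.3) there is a big and base point
free Cartier divisor $H\le m_0\pi^*L$. The divisor
$$
Q=\pi^*\left(3L-(K_X+B)-D\right)\simq(3p-2)\,\pi^*(K_X+B)
$$
is nef and big. By Kawamata-Viehweg vanishing,
$h^0(Y,K_Y+\lceil Q\rceil+jH)$ is given for $j\ge0$ by a polynomial in
$j$ of degree $n$. So for some $0\le j\le n$ there is a nonzero rational
function $\phi$ with ${\rm div}(\phi)+K_Y+\lceil Q\rceil+jH\ge0$. Put
$k=3+jm_0$ and $G={\rm div}(\phi)+kL$ on $X$. Comparing coefficients
along a prime divisor $T$ of $Y$ and using $\lceil y\rceil<y+1$, we get
$$
\ord_TG>\ord_TD-A(T).
$$
If $T$ is not exceptional, the left-hand side is an integer and
$A(T)\le1$. Hence $G$ is effective. Now take $T=E$. Q.E.D.

\bigbreak\noindent(2.5) {\it Proof of Theorem (2.1).} By (2.3), (2.4), and
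$v\ge v_0$, we have $\ord_ED\le C_1\varepsilon^{-1}v\,A(E)$ for all $D$
and $E$. This is (i).

\medbreak The deduction of (ii) is the standard one (see [Blum-Jonsson
2020, Theorem D]). Let $w$ be a valuation centered at $x$ with
$A(w)<\infty$, and let $t>0$ satisfy $t^n\vol(w)<v$. For large divisible
$m$, the number $h^0(X,m(K_X+B))$ exceeds the colength of $\{w\ge mt\}$.
So there is an effective $D\simq K_X+B$ with $w(D)\ge t$. By (i),
$A(w)\ge t\varepsilon/(C_1v)$. Since this holds for all such $t$, we get
$A(w)^n\vol(w)\ge\left(\varepsilon/(C_1v)\right)^nv$. Statement (iii)
follows from (ii) and (1.4). Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S3. Generation from Sections Without Common Zeros}

\bigbreak\noindent(3.1) {\it Setting for \S3, \S4, and \S5.} Let $(X,B)$ be
any projective klt pair of dimension $n\ge1$, let $L$ be an ample
${\mathbb Q}$-Cartier Weil divisor, and let $a\ge0$ be an integer such
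that $aL-(K_X+B)$ is nef. Let $r$ be the largest local index of $L$. Put
$$
{\mathcal R}=\bigoplus_{m\in{\mathbb Z}}{\mathcal O}_X(mL),\qquad
R=\Gamma(X,{\mathcal R})=\bigoplus_{m=0}^\infty\Gamma(X,mL).
$$
By (1.5), $H^i(X,mL)=0$ for $i>0$ and $m>a$.

\medbreak If a section of $mL$ does not vanish at $x$, then $mL$ is
Cartier at $x$ and the section is a unit of ${\mathcal R}$ near $x$.
Conversely, by Serre's theorem ${\mathcal O}_X(mL)$ is globally generated
for all large $m$. So if $m$ is a large multiple of the local index at
$x$, then some section of $mL$ does not vanish at $x$.

\medbreak For an integer $M\ge0$ let $Z_M$ be the common zero-set of all
sections of degrees $1,\dots,M$, with $Z_0=X$. Let $N_0$ be the least
$M$ for which $Z_M$ is empty.

\medbreak The next lemma plays the part which Skoda's theorem plays in
[Siu 2006, (3.7)]. It is the usual Koszul argument. What matters for us
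is that the sections need not have a common degree.

\bigbreak\noindent(3.2) {\it Lemma.} We have
$r\le N_0\le d(R)\le(n+1)N_0+a$. The relations among homogeneous
generators of degree $\le d(R)$ are generated in degree
$\le(n+2)d(R)+a$.

\medbreak\noindent{\it Proof.} The first two inequalities follow from
(3.1). Let $s_1,\dots,s_l$ be sections of positive degrees
$d_1,\dots,d_l\le M$ without common zeros. Near each point one of them is
a unit of ${\mathcal R}$, so that their Koszul complex is exact. Its part
of degree $m$ is an exact sequence of sheaves
$$
\cdots\to{\mathcal K}_2\to{\mathcal K}_1\to{\mathcal K}_0={\mathcal O}_X(mL)\to0,
$$
where ${\mathcal K}_q$ is a direct sum of sheaves ${\mathcal O}_X(m'L)$
with $m'\ge m-qM$.

\medbreak If $m>(n+1)M+a$, then $H^q({\mathcal K}_{q+1})=0$ for
$1\le q\le n$. Hence $\Gamma({\mathcal K}_1)\to\Gamma({\mathcal K}_0)$ is
surjective. With $M=N_0$ this gives the third inequality.

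\medbreak If $m>(n+2)M+a$, then $H^q({\mathcal K}_{q+2})=0$ for
$1\le q\le n$. Hence the complex of global sections is exact at
${\mathcal K}_1$. When the $s_j$ generate $R$, the homology at this
place is the part of degree $m$ of ${\rm Tor}_1(R,{\mathbb C})$ over the
polynomial ring in $l$ variables, which is the space of minimal
relations. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S4. Reduction of the Removal of Base Points to
Non-Vanishing}

\bigbreak By a {\it graded module} we mean a graded
${\mathcal R}$-module ${\mathcal G}=\bigoplus_{m\in{\mathbb Z}}{\mathcal G}_m$
whose pieces ${\mathcal G}_m$ are coherent ${\mathcal O}_X$-modules. We
say that it is {\it acyclic from degree $t$} if $H^i(X,{\mathcal G}_m)=0$
for all $i>0$ and $m\ge t$. The following lemma adapts the construction
of [Koll\'ar 1993] to Weil divisors.

\bigbreak\noindent(4.1) {\it Lemma.} Let $Z$ be an irreducible component of
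$Z_M$ and let $t=nM+a+1$. There is a nonzero graded module
${\mathcal G}$, acyclic from degree $t$, with the following property. If
$m\ge t$ and $\Gamma(X,{\mathcal G}_m)\ne0$, then some section of $mL$
does not vanish identically on $Z$.

\medbreak\noindent{\it Proof.} If $Z=X$, take ${\mathcal G}={\mathcal R}$.
Assume that $Z\ne X$. Let $k$ be a multiple of $M!$ with $kL$ Cartier. Let
${\mathfrak b}$ be the base ideal of the subsystem of $|kL|$ spanned by
the powers $s^{k/\deg s}$ of the sections $s$ of degrees $1,\dots,M$. Its
zero-set is $Z_M$.

\medbreak Take a log resolution $\pi:Y\to X$ of $B$, $L$, and
${\mathfrak b}$ which is a composite of blow-ups. We can arrange that a
simple normal crossing divisor $\sum E_i$ contains the exceptional locus
and the inverse images of all the supports, and that it supports an
effective divisor whose negative is $\pi$-ample. Put $A_i=A(E_i)$ and
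$b_i=\frac1k\,\ord_{E_i}{\mathfrak b}$. Then $\pi^*L-\sum b_iE_i$ is nef,
and $b_i>0$ if and only if $\pi(E_i)\subset Z_M$. Choose rational numbers
$0\le h_i<A_i$ such that $\pi^*L-\sum h_iE_i$ is ample.

\medbreak We claim that $A_i\le nMb_i$ for some $i$ with $\pi(E_i)=Z$.
Choose a closed point $x\in Z$ such that every $\pi(E_i)$ through $x$
contains $Z$. The log canonical threshold of ${\mathfrak b}$ at $x$ is the
minimum of $A_i/(kb_i)$ over the $i$ with $\pi(E_i)=Z$. It does not
change when we pass to the index one cover of $L$ near $x$, which is
\'etale in codimension one [Koll\'ar-Mori 1998, Proposition 5.20]. On
that cover the sections $s$ become functions. They generate an ideal
${\mathfrak a}$ which vanishes over $x$, and the pullback of
${\mathfrak b}$ lies in ${\mathfrak a}^{k/M}$. By (1.5) the threshold is at
most $nM/k$, and the claim follows.

\medbreak Let $c$ be the minimum of $(A_i-h_i)/b_i$ over the $i$ with
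$\pi(E_i)=Z$, and let $I_0$ be the set of those $i$ which attain it. Then
$0<c\le nM$. Put $\theta_i=cb_i+h_i-A_i$. We have $\theta_i=0$ for
$i\in I_0$, and $\theta_i<0$ for every other $i$ with
$\pi(E_i)\supset Z$. Choose a rational number $0<\tau<1$ such that
$\pi^*L-\sum h_iE_i+\tau\sum_{i\in I_0}E_i$ is ample, and put
$$
Q_m=\pi^*\left(mL-K_X-B\right)-\sum(cb_i+h_i)E_i,\qquad
Q'_m=Q_m+\tau\sum_{i\in I_0}E_i,
$$
$$
{\mathcal J}_m=\pi_*{\mathcal O}_Y\left(K_Y+\lceil Q_m\rceil\right),\qquad
{\mathcal J}'_m=\pi_*{\mathcal O}_Y\left(K_Y+\lceil Q'_m\rceil\right).
$$
Since $A_i\le1$ when $E_i$ is not exceptional, both are subsheaves of
${\mathcal O}_X(mL)$. The sheaf ${\mathcal J}_m$ consists of the local
sections $s$ with $\ord_{E_i}s>\theta_i$ for all $i$. The sheaf
${\mathcal J}'_m$ is defined by the same conditions with those for
$i\in I_0$ omitted. So ${\mathcal J}=\bigoplus{\mathcal J}_m$ and
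${\mathcal J}'=\bigoplus{\mathcal J}'_m$ are graded ideals of
${\mathcal R}$ with ${\mathcal J}\subset{\mathcal J}'$. Let
${\mathcal G}={\mathcal J}'/{\mathcal J}$. At the generic point of $Z$ the
constant function $1$ belongs to ${\mathcal J}'_0$ and not to
${\mathcal J}_0$. Hence ${\mathcal G}\ne0$.

\medbreak We can write
\begin{align*}
Q_m={}&(m-a-c-1)\,\pi^*L+\pi^*(aL-K_X-B)\\
&+c\left(\pi^*L-\sum b_iE_i\right)+\left(\pi^*L-\sum h_iE_i\right).
\end{align*}
So $Q_m$ and $Q'_m$ are ample for $m\ge t$. By absolute and relative
Kawamata-Viehweg vanishing, ${\mathcal J}$ and ${\mathcal J}'$ are acyclic
from degree $t$. The same is then true of ${\mathcal G}$, and for
$m\ge t$ every section of ${\mathcal G}_m$ lifts to a section $s$ of
${\mathcal J}'_m$. If the given section is nonzero, then $s$ is not a
section of ${\mathcal J}_m$, so that $\ord_{E_i}s=0$ for some $i\in I_0$.
This means that $s$ does not vanish at the generic point of
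$\pi(E_i)=Z$. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S5. A Uniform Non-Vanishing Theorem}

\bigbreak\noindent(5.1) {\it Theorem (Non-Vanishing).} For every $n$ and
every $0<\eta\le1$ there is a constant $K=K(n,\eta)\ge1$ with the
following property. In the setting (3.1), let $N\ge\max(N_0,Kr)$ and
$1\le t\le N$ be integers. Let ${\mathcal G}$ be a nonzero graded module
which is acyclic from degree $t$. Then $\Gamma(X,{\mathcal G}_m)\ne0$ for
some $m$ with $t\le m\le t+\eta N$.

\bigbreak\noindent(5.2) {\it Idea of the Proof.} Let
$f(m)=\chi(X,{\mathcal G}_m)$. If $kL$ is Cartier, then
${\mathcal G}_{m+k}={\mathcal G}_m\otimes{\mathcal O}_X(kL)$. Hence
$$
f(m)=\sum_\zeta\varphi_\zeta(m)\,\zeta^m\qquad(m\in{\mathbb Z}),
$$
where $\zeta$ runs through finitely many roots of unity and each
$\varphi_\zeta$ is a polynomial of degree $\le n$. For $m\ge t$ we have
$f(m)=h^0(X,{\mathcal G}_m)\ge0$, and $f$ is not identically zero by
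Serre's theorem.

\medbreak We will see that every $\zeta\ne1$ which occurs has order
$\le r$. So $f$ looks like the polynomial $\varphi_1$ when it is averaged
over lengths much greater than $r$. A polynomial of degree $\le n$ which
is small on an interval is small everywhere. Where $f\ge0$, smallness of
the averages means smallness of $f$ itself. The difficulty is that the
error in the averaging involves the degrees $m<t$, where we know nothing
about the sign of $f$. Lemma (5.4) controls these degrees by the higher
ones. The number $N_0$, which we want to bound, enters there, but it is
absorbed in \S6 because $\eta$ is arbitrarily small.

\bigbreak\noindent(5.3) {\it Lemma.} If $\zeta$ has order $q>r$, then
$\varphi_\zeta=0$.

\medbreak\noindent{\it Proof.} No local index is divisible by $q$. So the
local index at any point has arbitrarily large multiples which are not
divisible by $q$. By (3.1) there are sections without common zeros whose
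degrees $d_1,\dots,d_l$ are not divisible by $q$. Their Koszul complex
with coefficients in ${\mathcal G}$ is exact. Taking Euler
characteristics gives $\prod_j(1-\sigma^{d_j})f=0$, where
$(\sigma f)(m)=f(m-1)$. The operator $\sigma$ preserves each space of
functions of the form $\varphi(m)\zeta^m$ with $\varphi$ a polynomial.
On this space $1-\sigma^{d_j}$ is injective, because $\zeta^{d_j}\ne1$.
Q.E.D.

\bigbreak\noindent(5.4) {\it Lemma.} For every real number
$T\ge\max(N_0,t)$,
$$
\sum_{|m|\le T}|f(m)|\le2^{n+2}\sum_{T\le m\le(3n+4)T}f(m).
$$

\medbreak\noindent{\it Proof.} Every section of positive degree $\le N_0$
has a power whose degree lies in $[2T,3T]$. So the elements of
$V=\bigoplus_{2T\le m\le3T}\Gamma(X,mL)$ have no common zero as functions
on the $(n+1)$-dimensional variety ${\rm Spec}_X{\mathcal R}$. Hence
$n+2$ general elements $g_0,\dots,g_{n+1}$ of $V$ have no common zero
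there. They are not homogeneous, but they generate the unit ideal of
${\mathcal R}$ over every affine open subset of $X$.

\medbreak Let $(C^\bullet,\delta)$ be the \v Cech complex of
${\mathcal G}$ for a finite affine cover of $X$. It carries the grading
by $m$, which we call the weight, and $\delta$ preserves weights. Put
$\Lambda^q=\bigwedge^q{\mathbb C}^{n+2}$, and let
$\partial:C^j\otimes\Lambda^q\to C^j\otimes\Lambda^{q+1}$ be the exterior
product with $(g_0,\dots,g_{n+1})$. It commutes with $\delta$ and raises
weights by amounts in $[2T,3T]$. For each $j$ the complex
$(C^j\otimes\Lambda^\bullet,\partial)$ is exact, and in particular
$\partial$ is injective on $C^j\otimes\Lambda^0$.

\medbreak Fix $0\le i\le n$. We construct an injective linear map
$$
\bigoplus_{|m|\le T}H^i(X,{\mathcal G}_m)\longrightarrow
\Lambda^{i+1}\otimes\bigoplus_{T\le m\le(3i+4)T}\Gamma(X,{\mathcal G}_m).
\leqno{(5.4.1)}
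$$
All the choices below are made linearly and preserve weights. Represent a
class on the left by a cocycle $\xi_0\in C^i$. Then $\partial\xi_0$ is a
$\delta$-cocycle with weights in $[T,4T]$. If $i>0$, acyclicity gives
$\xi_1\in C^{i-1}\otimes\Lambda^1$ with $\delta\xi_1=\partial\xi_0$.
Continuing, we obtain $\xi_q\in C^{i-q}\otimes\Lambda^q$ for
$1\le q\le i$ such that $\delta\xi_q=\partial\xi_{q-1}$, and such that
$\partial\xi_q$ is a $\delta$-cocycle with weights in $[T,(3q+4)T]$. The
map (5.4.1) sends the class to $\partial\xi_i$.

\medbreak Suppose that $\partial\xi_i=0$. If $i=0$, then $\xi_0=0$. If
$i>0$, then $\xi_i=\partial\omega_{i-1}$ for some
$\omega_{i-1}\in C^0\otimes\Lambda^{i-1}$, and so
$\partial(\xi_{i-1}-\delta\omega_{i-1})=0$. By descending induction we
find $\omega_q\in C^{i-q-1}\otimes\Lambda^q$ with
$\partial(\xi_q-\delta\omega_q)=0$. Indeed, for $q>0$ we write
$\xi_q-\delta\omega_q=\partial\omega_{q-1}$ and apply $\delta$. For $q=0$
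we get $\xi_0=\delta\omega_0$. Thus (5.4.1) is injective. The lemma
follows by taking dimensions and summing over $i$. Q.E.D.

\bigbreak\noindent(5.5) {\it Averaging.} Let $N\ge\max(N_0,r,t)$. Put
$$
F(T)=\sum_{|m|\le T}|f(m)|,\qquad
\mu=\sup_{T\ge N}\left(\frac NT\right)^{n+1}F(T).
$$
Then $0<\mu<\infty$. We claim that for every smooth function $\psi$ on
${\mathbb R}$ with compact support and every $T\ge N$,
$$
\left|\sum_m\psi\left(\frac mT\right)f(m)-
\int\psi\left(\frac xT\right)\varphi_1(x)\,dx\right|
\le C_\psi\,\frac rN\,\mu\left(\frac TN\right)^{n+1},
\leqno{(5.5.1)}
$$
where $C_\psi$ depends only on $\psi$ and $n$.

\medbreak To prove this, fix a Schwartz function $\kappa$ whose Fourier
transform $\int\kappa(y)e^{-2\pi\sqrt{-1}\,\xi y}dy$ equals $1$ near
$\xi=0$ and has support in $(-1,1)$. By (5.3), every
$\zeta=e^{2\pi\sqrt{-1}\,\theta}\ne1$ which occurs in $f$ has $\theta$ at
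distance $\ge\frac1r$ from ${\mathbb Z}$. So in the Poisson summation
formula only the term with $\zeta=1$ and frequency $0$ survives, and we
get
$$
\frac1r\sum_mf(m)\,\kappa\left(\frac{x-m}r\right)=\varphi_1(x)\qquad(x\in{\mathbb R}).
$$
Therefore
$$
\int\psi\left(\frac xT\right)\varphi_1(x)\,dx=
\sum_mf(m)\int\psi\left(\frac{m+ry}T\right)\kappa(y)\,dy .
$$
We have $\int\kappa=1$ and $r\le T$. By the mean value theorem and the
decay of $\psi'$ and $\kappa$, the last integral differs from $\psi(m/T)$
by at most a constant times $\frac rT\left(1+|m|/T\right)^{-n-2}$.
Finally,
$$
\sum_m|f(m)|\left(1+\frac{|m|}T\right)^{-n-2}\le
F(T)+\sum_{j=0}^\infty2^{-j(n+2)}F\left(2^{j+1}T\right),
$$
and the right-hand side is at most $(1+2^{n+2})\,\mu\,(T/N)^{n+1}$. This
proves (5.5.1).

\bigbreak\noindent(5.6) {\it Proof of Theorem (5.1).} Suppose that $f(m)=0$
for $t\le m\le t+\eta N$. We write $C$ for constants which depend only on
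$n$ and $\eta$.

\medbreak For each integer $0\le l\le4/\eta$ fix a nonzero smooth function
$\psi_l\ge0$ with support in $[l\eta/2,(l+1)\eta/2]$. Since $1\le t\le N$,
one of these intervals is contained in $[t/N,t/N+\eta]$. For that $l$ we
apply (5.5.1) with $T=N$ and $\psi(u)=u^j\psi_l(u)$. The sum over $m$
vanishes, and we obtain
$$
\left|\int u^j\psi_l(u)\,N\varphi_1(Nu)\,du\right|\le C\,\frac rN\,\mu
\qquad(0\le j\le n).
$$
The matrix $\left(\int u^{j+j'}\psi_l(u)\,du\right)_{0\le j,j'\le n}$ is
positive definite. Hence all coefficients of the polynomial
$N\varphi_1(Nu)$ in $u$ are at most $C\frac rN\mu$ in absolute value.

\medbreak Now fix a smooth $\psi\ge0$ which equals $1$ on $[1,3n+4]$ and
has support in $[\frac12,3n+5]$. Let $T\ge2N$. The bound for the
coefficients gives
$$
\left|\int\psi\left(\frac xT\right)\varphi_1(x)\,dx\right|\le
C\,\frac rN\,\mu\left(\frac TN\right)^{n+1}.
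$$
We have $f(m)\ge0$ wherever $\psi(m/T)\ne0$. So by (5.4) and (5.5.1),
$$
F(T)\le2^{n+2}\sum_m\psi\left(\frac mT\right)f(m)\le
C\,\frac rN\,\mu\left(\frac TN\right)^{n+1}.
$$
For $N\le T\le2N$ the same bound, with a larger $C$, follows from
$F(T)\le F(2N)$. Taking the supremum over $T$ gives
$\mu\le C\frac rN\mu$. This is impossible when $K>C$. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S6. Completion of the Proof of the Degree Bound}

\bigbreak\noindent(6.1) {\it Theorem (Generation in Terms of Local
Indices).} There is a constant $C_2=C_2(n)$ with the following property.
Let $(X,B)$ be a projective klt pair of dimension $n$, let $L$ be an ample
${\mathbb Q}$-Cartier Weil divisor whose largest local index is $r$, and
let $a\ge0$ be an integer with $aL-(K_X+B)$ nef. Then
$R=\bigoplus_{m\ge0}\Gamma(X,mL)$ has a presentation whose generators and
relations have degree $\le C_2(r+a)$. Moreover $d(R)\ge r$.

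\medbreak\noindent{\it Proof.} Put $\gamma=1+n+\cdots+n^n$,
$\eta=\frac1{4\gamma}$, and $K=K(n,\eta)$. By (3.2) it suffices to show
that
$$
N_0\le\max\left(Kr,\ 4\gamma(a+1)\right).
$$
Suppose the contrary. Define a nondecreasing sequence of integers by
$$
M_0=0,\qquad M_{j+1}=nM_j+a+1+\lfloor\eta N_0\rfloor .
$$
Then $M_{n+1}\le\gamma(a+1+\eta N_0)<N_0$.

\medbreak Let $0\le j\le n$ and let $Z$ be an irreducible component of
$Z_{M_j}$. Lemma (4.1) gives a graded module which is acyclic from degree
$t=nM_j+a+1$, and $t\le M_{j+1}\le N_0$. By Theorem (5.1) with $N=N_0$,
this module has a nonzero section of some degree between $t$ and
$M_{j+1}$. By (4.1) again, $Z$ is not contained in $Z_{M_{j+1}}$. It
follows by induction that $\dim Z_{M_j}\le n-j$ and that $Z_{M_{n+1}}$ is
empty. This contradicts the definition of $N_0$. Q.E.D.

\bigbreak\noindent(6.2) {\it Proof of Part (a) of the Main Theorem.} By
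(1.1) we can replace $(X,B)$ by its log canonical model. Let
$L=p(K_X+B)$. By (2.1) its largest local index satisfies
$r\le(nC_1)^n\varepsilon^{-n}v^{n-1}$. The divisor $L-(K_X+B)$ is nef, so
that (6.1) applies with $a=1$ and gives generators and relations of
degree $\le2C_2r$. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S7. Lower Bounds for the Exponent}

\bigbreak The examples come from toric varieties. The aim is to find a
lattice polytope of small volume such that the polytope of the adjoint
divisor has a vertex with a large denominator. When there is no boundary,
this second polytope is the Fine interior studied in [Batyrev 2023]. For
$n=2$ the mechanism of (7.2), a long chain of $(-2)$-curves with
coefficient $\frac12$, appears in an example of [Cascini-Zhang 2014, \S4].

\medbreak We regard the points of the character lattice as integral linear
forms on ${\mathbb R}^n$. The {\it denominator} of a rational form $u$ is
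the least $m\ge1$ with $mu$ integral. In this section $c$ and $C$ denote
positive constants which do not depend on the parameter $s$ below.

\bigbreak\noindent(7.1) {\it Lemma.} Let $P$ be an $n$-dimensional lattice
polytope of forms which contains $0$, and let
$\sigma\subset{\mathbb R}^n$ be the cone where all forms in $P$ are
nonnegative. Let $e$ be a positive integer and $u\in eP$ a rational form.
Let $\nu_1,\dots,\nu_n\in\sigma$ be linearly independent primitive lattice
vectors. Take a smooth projective toric variety $X$ whose fan refines the
normal fan of $P$ and has the $\nu_j$ among its primitive ray generators
$\rho$. Let $H$ be the base point free toric divisor with polytope
$(e+2)P$. Let $0\le b_\rho<1$ be numbers in $\frac1p{\mathbb Z}$ such that
$$
u(\rho)\ge1-b_\rho\quad{\rm for\ all\ }\rho\in\sigma,\qquad
u(\nu_j)=1-b_{\nu_j}\quad{\rm for\ all\ }j.
$$
Then the polytope $F$ of $D=K_X+H+\sum b_\rho D_\rho$ satisfies
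$u+P\subset F\subset(e+2)P$, and
$d\left(\bigoplus_m\Gamma(X,mpD)\right)$ is at least the denominator of
$pu$.

\medbreak\noindent{\it Proof.} Put $\mu_\rho=-\min_{y\in P}y(\rho)$. The
polytope $F$ is defined by the inequalities
$$
y(\rho)\ge-(e+2)\mu_\rho+1-b_\rho .
$$
So $F\subset(e+2)P$. If $\rho\in\sigma$, then $\mu_\rho=0$ and the
inequality holds on $u+P$ by assumption. If $\rho\notin\sigma$, then
$\mu_\rho\ge1$, and on $u+P\subset(e+1)P$ we have
$y(\rho)\ge-(e+1)\mu_\rho\ge-(e+2)\mu_\rho+1$. Hence $u+P\subset F$. The
inequalities for $\nu_1,\dots,\nu_n$ are equalities at $u$, so that $u$ is
a vertex of $F$.

\medbreak The ring is the semigroup ring of the lattice points $(m,y)$ with
$y\in mpF$. The first nonzero lattice point on the extremal ray through
$(1,pu)$ is not a sum of two nonzero elements of this semigroup. Its degree
is the denominator of $pu$. Q.E.D.

\bigbreak In the two constructions $s$ is a positive integer parameter and
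$\ell_i=1+i\cdot n!\cdot s$ for $1\le i\le n$. These integers are pairwise
coprime, and $s\le\ell_i\le Cs$.

\bigbreak\noindent(7.2) {\it Proof of Part (b) of the Main Theorem.} Use
coordinates $z,y_1,\dots,y_{n-1}$ on ${\mathbb R}^n$. Let $P$ be the convex
hull of $0$ and the forms $y_i$ and $\ell_iz-y_i$ for $1\le i\le n-1$. Then
$\sigma=\{0\le y_i\le\ell_iz\}$. The polytope $P$ is long only in the
direction of $z$, and its volume lies between $cs$ and $Cs$. Put
$$
u=\frac z2+\sum_{i=1}^{n-1}\frac{y_i}{2\ell_i}.
$$
Writing $\ell_1z=y_1+(\ell_1z-y_1)$, we see that $u\in P$. Every nonzero
lattice point of $\sigma$ has $z\ge1$ and therefore $u\ge\frac12$. Let
$\nu_n=(1,0,\dots,0)$. For $1\le i\le n-1$ let $\nu_i$ be the vector with
$z=1$, $y_i=\ell_i$, and all other coordinates $0$. Then
$u(\nu_n)=\frac12$ and $u(\nu_i)=1$ for $i<n$. So (7.1) applies with $e=1$
and $p=2$, if we set $b_\rho=0$ for $\rho=\nu_1,\dots,\nu_{n-1}$ and
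$b_\rho=\frac12$ for all other $\rho$.

\medbreak Let $H'$ be a general member of $|2H|$ and let
$B=\frac12H'+\sum b_\rho D_\rho$. By Bertini's theorem $(X,B)$ is log
smooth, and all coefficients of $B$ are $\frac12$. We have
$2(K_X+B)\sim2D$. The volume $v=n!\,\vol(F)$ lies between $cs$ and $Cs$,
while
$$
d(R)\ge\ell_1\cdots\ell_{n-1}\ge s^{n-1}.
$$
Q.E.D.

\bigbreak\noindent(7.3) {\it Proof of Part (c) of the Main Theorem.} Without
a boundary we must have $u\ge1$ at all nonzero lattice points of $\sigma$.
We achieve this at the cost of a second long direction of $P$ and of about
$\log_2n$ auxiliary variables. Put
$$
J=n-1,\qquad q=\lceil\log_2J\rceil,\qquad k=J-q-1\ge1 .
$$

\medbreak\noindent(7.3.1) {\it An Auxiliary Cone Independent of $s$.} On
${\mathbb R}^{q+1}$ with coordinates $h,\beta_0,\dots,\beta_{q-1}$ put
$z=\sum_j2^j\beta_j$ and $g_i=\max(z-ih,0)$ for $1\le i\le J-2$. For
$0\le j\le J-1$ let $e_j$ be the point with $h=1$ whose other coordinates
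are the binary digits of $j$, so that $z(e_j)=j$. The functions
$h,z,g_1,\dots,g_{J-2}$ form a basis of the space of functions on the
finite set $\{e_0,\dots,e_{J-1}\}$. The functions
$h,\beta_0,\dots,\beta_{q-1}$ are linearly independent on this set, and
their span contains $z$. Hence there is a set $I$ of $k$ indices such that
$h,\beta_0,\dots,\beta_{q-1}$ and the $g_i$ with $i\in I$ form a basis. Put
$g=\sum_{i\in I}g_i$.

\medbreak Add a coordinate $w$, and let $\tau\subset{\mathbb R}^{q+2}$ be
the cone spanned by the points $(e_j,g(e_j))$. It has the following
properties.
\begin{itemize}
\item[(i)] $w\ge g$ on $\tau$, because $g$ is convex and homogeneous.
\item[(ii)] The only lattice points of $\tau$ with $h=1$ are its
generators, because the $e_j$ are distinct vertices of a unit cube. In
particular $w=g$ at these points.
\item[(iii)] $w>g$ somewhere on $\tau$. Otherwise $g$ would agree with a
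linear form on the $e_j$, contrary to the choice of $I$.
\end{itemize}
Let $\lambda$ be the infimum of $(h-1)/(w-g)$ over the lattice points of
$\tau$ with $w>g$. It is attained. Indeed, the maximum of $(w-g)/h$ on
$\tau-\{0\}$ is attained on a rational ray, hence at a lattice point, and
any lattice point with a larger value of $h$ gives a larger quotient
$(h-1)/(w-g)$. By (ii), $\lambda$ is a positive rational number. Let
$(e_*,w_*)$ be a lattice point which attains it. Then
$$
h-\lambda(w-g)\ge1\quad{\rm at\ all\ nonzero\ lattice\ points\ of\ }\tau,
$$
with equality at the generators and at $(e_*,w_*)$.

\medbreak\noindent(7.3.2) {\it The Polytope.} Add $k$ more coordinates $x_i$
for $i\in I$. The dimension is now $q+2+k=n$. Let $P$ be the convex hull of
$0$, of a fixed finite set of integral forms defining $\tau$, and of the
forms
$$
x_i,\qquad x_i-\ell_i(z-ih),\qquad J\ell_ih-x_i\qquad(i\in I).
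$$
Then $\sigma$ consists of the points over $\tau$ with
$\ell_ig_i\le x_i\le J\ell_ih$. It contains no line, so $P$ has dimension
$n$. The polytope $P$ lies within a bounded distance of a disk of radius
$Cs$ in the plane spanned by $h$ and $z$. Hence $\vol(P)\le Cs^2$. Put
$$
u=h-\lambda w+\lambda\sum_{i\in I}\frac{x_i}{\ell_i}.
$$
A nonzero lattice point of $\sigma$ lies over a nonzero lattice point of
$\tau$, and so satisfies $u\ge h-\lambda(w-g)\ge1$. Equality holds at the
$J+1=n$ lattice points which lie over $(e_j,g(e_j))$ and $(e_*,w_*)$ and
have $x_i=\ell_ig_i$. These points are therefore primitive. They are
linearly independent, because the first $J$ of them are independent by the
choice of $I$ and lie in the hyperplane $w=\sum x_i/\ell_i$, which does not
contain the last one.

\medbreak In the coordinates $x_i/\ell_i$ neither $\sigma$ nor $u$ depends
on $s$, and $u\ge0$ on $\sigma$. By the lemma of Farkas, $u$ is a
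nonnegative combination, with coefficients independent of $s$, of the forms
defining $\tau$ and of the three displayed forms divided by $\ell_i$. So
$u\in eP$ for an integer $e$ independent of $s$. Thus (7.1) applies with
$p=1$ and all $b_\rho=0$. Since the $\ell_i$ are pairwise coprime and
$\lambda$ is fixed, the denominator of $u$ is at least $cs^k$.

\medbreak\noindent(7.3.3) {\it The Manifold.} Let $Y\to X$ be the double
cover branched along a general member of $|2H|$. Then $Y$ is a projective
manifold and $K_Y$ is the pullback of $D=K_X+H$. So $Y$ is of general type,
with volume $v=2\,n!\,\vol(F)\le Cs^2$. The ring $\bigoplus_m\Gamma(X,mD)$ is
the ring of invariants of an involution of the canonical ring $R$ of $Y$.
It is therefore generated in degree $\le2d(R)$. Hence $d(R)\ge cs^k$, which
gives $d(R)\ge cv^{k/2}$. By Part (a), $v\to\infty$ as $s\to\infty$. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S8. Remarks on the Hypotheses and on What Remains
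Open}

\bigbreak\noindent(8.1) {\it Sharpness of the Intermediate Results.} None of
the three powers of $v$ in Theorem (2.1) can be improved, because by (2.5)
and (6.2) any improvement would contradict Part (b) of the Main Theorem. In
Theorem (6.1) the linear dependence on $r$ is optimal because $d(R)\ge r$.
The linear dependence on $a$ is also optimal. A Weierstrass point $L$ on a
hyperelliptic curve of genus $g$ has $r=1$, $a=2g-2$, and $d(R)=2g+1$.

\bigbreak\noindent(8.2) {\it The Assumption of General Type Is Needed.} For
smaller Kodaira dimension, the dimension and the leading coefficient of the
growth of the plurigenera do not bound $d(R)$. Let $r\ge3$. Take a cyclic
cover of ${\mathbb P}_1$ of degree $r$ which is totally ramified over four
points $P_1,\dots,P_4$ and unramified elsewhere. Divide its product with an
elliptic curve by ${\mathbb Z}/r$, acting faithfully on the second factor by
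translations. The canonical ring of the quotient surface is
$$
\bigoplus_m\Gamma\left({\mathbb P}_1,\lfloor mD\rfloor\right),\qquad
D=K_{{\mathbb P}_1}+\left(1-\frac1r\right)(P_1+\cdots+P_4).
$$
Here $\frac23\le\deg D<2$. Some generator $\phi$, of degree $m$ say, must
have $P_1$ outside the support of ${\rm div}(\phi)+mD$, and this forces $r$
to divide $m$.

\bigbreak\noindent(8.3) {\it The Constants.} The constant $C_2(n)$ can be
computed from the proof. The constant $C(n,p)$ can be computed from it and
from the numbers $v_0$ and $m_0$ of (1.3). We do not give values for $v_0$
and $m_0$, and we make no claim that the power of $\varepsilon$ is optimal.

\bigbreak\noindent(8.4) {\it The Exponent Without a Boundary.} Let $e(n)$ be
the infimum of the numbers $e\ge0$ such that $d(R)=O(v^e)$ for the
canonical rings of all $n$-dimensional manifolds of general type. We have
proved that
$$
\frac{n-2-\lceil\log_2(n-1)\rceil}2\le e(n)\le n-1\qquad(n\ge5).
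$$
In particular no bound which is linear in the volume holds for $n\ge8$.
Canonical models of surfaces are Gorenstein, so that $e(2)=0$, and the
exponent $n-1$ is not optimal for surfaces without a boundary.

\medbreak For threefolds $\frac12\le e(3)\le2$. For the lower bound, take
$s\ge3$ and apply (7.1) and (7.3.3) to the convex hull $P$ of $0$, $y$,
$sx-y$, $sz-y$, which has volume $s^2/6$, and to $u=x+z-y/s\in P$. On
$\sigma$ we have $u\ge\max(x,z)$, and $u=1$ at the points
$(x,y,z)=(1,0,0)$, $(0,0,1)$, and $(1,s,1)$.

\medbreak The exact value of $e(n)$ for $n\ge3$ is not determined here. By
Theorem (6.1), finding it is the same as finding the growth of the largest
local index of a canonical model as a function of the volume.

\bigbreak\noindent{\it References}

\medbreak\noindent[Batyrev 2023] V. Batyrev, Canonical models of toric
hypersurfaces. {\it Algebr. Geom.} {\bf 10} (2023), 394--431.

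\medbreak\noindent[Bie-Du-Yu 2026] P. Bie, P. Du, and Z. Yu, Sharp
polynomial upper bounds for anticanonical volumes, arXiv:2610.10537.

\medbreak\noindent[Birkar-Cascini-Hacon-McKernan 2010] C. Birkar, P.
Cascini, C. D. Hacon, and J. McKernan, Existence of minimal models for
varieties of log general type. {\it J. Amer. Math. Soc.} {\bf 23} (2010),
405--468.

\medbreak\noindent[Blum-Jonsson 2020] H. Blum and M. Jonsson, Thresholds,
valuations, and K-stability. {\it Adv. Math.} {\bf 365} (2020), 107062.

\medbreak\noindent[Cascini-Zhang 2014] P. Cascini and D.-Q. Zhang, Effective
finite generation for adjoint rings. {\it Ann. Inst. Fourier} {\bf 64}
(2014), 127--144.

\medbreak\noindent[Ciliberto 1983] C. Ciliberto, Sul grado dei generatori
dell'anello canonico di una superficie di tipo generale. {\it Rend. Sem.
Mat. Univ. Politec. Torino} {\bf 41} (1983), 83--111.

\medbreak\noindent[Hacon-McKernan-Xu 2014] C. D. Hacon, J. McKernan, and C.
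Xu, ACC for log canonical thresholds. {\it Ann. of Math.} {\bf 180} (2014),
523--571.

\medbreak\noindent[Hacon-McKernan-Xu 2018] C. D. Hacon, J. McKernan, and C.
Xu, Boundedness of moduli of varieties of general type. {\it J. Eur. Math.
Soc.} {\bf 20} (2018), 865--901.

\medbreak\noindent[Han-Qi-Zhuang 2025] J. Han, L. Qi, and Z. Zhuang,
Boundedness in general type MMP, arXiv:2506.20183.

\medbreak\noindent[Koll\'ar 1993] J. Koll\'ar, Effective base point freeness.
{\it Math. Ann.} {\bf 296} (1993), 595--605.

\medbreak\noindent[Koll\'ar et al.\ 1992] J. Koll\'ar et al., {\it Flips and
Abundance for Algebraic Threefolds}, Ast\'erisque {\bf 211} (1992).

\medbreak\noindent[Koll\'ar-Mori 1998] J. Koll\'ar and S. Mori, {\it
Birational Geometry of Algebraic Varieties}, Cambridge University Press 1998.

\medbreak\noindent[Li 2018] C. Li, Minimizing normalized volumes of
valuations. {\it Math. Z.} {\bf 289} (2018), 491--513.

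\medbreak\noindent[OpenAI 2026] OpenAI, Log abundance in characteristic zero,
preprint, September 24, 2026.

\medbreak\noindent[Siu 2006] Y.-T. Siu, A general non-vanishing theorem and
an analytic proof of the finite generation of the canonical ring,
arXiv:math/0610740.

\medbreak\noindent[Xu-Zhuang 2021] C. Xu and Z. Zhuang, Uniqueness of the
minimizer of the normalized volume function. {\it Camb. J. Math.} {\bf 9}
(2021), 149--176.

\end{document}
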